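# Sharp dimension growth and cubic thin sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dimension growth bound over $\mathbb Q$ in its optimal uniform form. A projective variety of dimension $m$ and degree at least $2$ has $O(B^m)$ rational points of height at most $B$. The only exceptions are certain ruled quadrics, which need one factor $\log B$. We also answer Serre's question on thin sets for covers of degree three. The main tool extends Salberger's global determinant method from surfaces to all dimensions.

## 1. Introduction

A *variety* is an integral closed subscheme defined over $\mathbb Q$. Let $X\subset\mathbb P^N$ have dimension $m\ge1$ and degree $d\ge2$, and let $N(X,B)$ count its rational points of height at most $B$. Serre [Se] asked whether $N(X,B)\ll_X B^m(\log B)^\gamma$. He asked the same question for the image of the rational points of a cover of $\mathbb P^m$ of degree at least $2$. Heath-Brown [HB] conjectured the bound $O(B^{m+\varepsilon})$ uniformly in $X$.

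The best previous results are as follows. They are uniform in $X$ unless indicated.

* For $d\ge5$, Castryck, Cluckers, Dittmann and Nguyen [CCDN] proved $O(B^m)$, building on [HB, BHS, S1, W].
* For $d=4$, Binyamini, Cluckers and Novikov [BCN] proved $O(B^m(\log B)^{O(1)})$.
* For $d=3$, Salberger proved $O_{X,\varepsilon}(B^{m+\varepsilon})$ in [S1] and $O(B^{m+1/7+\varepsilon})$ in [S2]. A recent preprint of Huang and Liu [HL] obtains $O(B^{m+\varepsilon})$ over any number field, and $O(B^2)$ for cubic surfaces.
* For $d=2$, Heath-Brown [HB] proved $O(B^{m+\varepsilon})$. For smooth quadric surfaces, Browning and Heath-Brown [BH] conjectured $O(B^2)$, or $O(B^2\log B)$ if the discriminant is a square. Comtat [Co] proved this. His estimate in higher dimension counts only points lying on no rational line.
* For a fixed cover of degree $d$, Buggenhout, Cluckers, Salberger, Santens and Vermeulen [BCSSV] answered Serre's question when $d\ge4$. For $d=3$ they obtained the exponent $m-1+2/\sqrt3$. Broberg [Br] had obtained $2+\varepsilon$ for $d=3$, $m=2$.

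**Theorem 1.** *Let $X\subset\mathbb P^N$ be a variety of dimension $m\ge1$ and degree $d\ge2$. For $B\ge2$,*
$$N(X,B)\ll_{N,d}B^m,$$
*unless $X$ is a quadric with $m\ge2$ containing infinitely many rational $(m-1)$-planes. In that case $N(X,B)\ll_N B^m\log B$.*

*If $d\ge3$, there is $\eta=\eta(N,d)>0$ such that all but $O_{N,d}(B^{m-\eta})$ of these points lie on rational $(m-1)$-planes in $X$.*

The order $B^m$ is attained whenever $X$ contains a rational $(m-1)$-plane. The logarithm is needed for the surfaces $x_0x_1=x_2x_3$ and $x_0x_1=x_2^2$, and for cones over them. The new cases of the first assertion are degrees $2$, $3$ and $4$. For cubics, even Serre's logarithmic bound for a fixed $X$ was not known in general.

**Theorem 2.** *Let $X$ be a variety and let $\pi:X\to\mathbb P^m$ be a dominant, generically finite morphism of degree $3$. Then $\pi(X(\mathbb Q))$ contains $O_\pi(B^m)$ points of height at most $B$.*

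With [BCSSV], this answers Serre's question for all covers of degree at least $3$. Double covers remain open.

Apart from quadrics, both theorems rest on the following method.

**Theorem 3.** *Let $X\subset\mathbb P^N$ be a variety of dimension $m$ and degree $d$, and let $\theta>0$. The rational points of $X$ of height at most $B$ can be covered by subvarieties of $X$ such that:*

* *for $0\le k\le m$, there are $O_{N,d,\theta}\big(B^{\theta(m-k)}(\log B)^{O_m(1)}\big)$ of dimension $k$;*
* *those of dimension $k\ge1$ have degree at most $\big(\frac{k+1}{k\theta}\big)^k$.*

Taking $\theta$ slightly larger than $\frac{m+1}{m}d^{-1/m}$ leaves $O(B^{(m+1)/d^{1/m}+\varepsilon})$ points outside proper subvarieties of positive dimension and small degree. For $m=1$ this is Heath-Brown's exponent $2/d$. For $m=2$ it is Salberger's exponent $3/\sqrt d$.

**Method.** The obstacle to iterating the global determinant method is that it produces subvarieties of very large degree. Proposition 2.1 cuts such a subvariety by a polynomial whose degree is barely larger than that of its defining equations. The local determinant estimate comes from [BP, HB], and the use of many primes from [S1]. Wronskians were used for curves in [BP, BCN], and hypersurfaces of large degree were treated in [BCK]. For quadrics we instead use Kneser neighbours and a Margulis function, as constructed in [EMM, BQ].

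**Conventions.** We write $\|F\|$ for the largest absolute value of a coefficient of $F$. "Bounded" quantities and implied constants may depend on dimensions, degree bounds and fixed exponents, but never on coefficients. Varieties of bounded degree form bounded families. So sets defined from them by algebraic conditions have bounded degree, and general linear choices can be made with bounded integer coefficients. We use four standard facts.

* **(T)** An affine algebraic set of dimension $k$ and total degree $D$ has $O(DB^k)$ integer points in a cube of side $B$.
* **(H)** Let $F$ be a primitive irreducible integer polynomial of bounded degree. By Cramer's rule, either $\|F\|\le B^{O(1)}$, or the integer zeros of $F$ with $|x|\le B$ are zeros of a polynomial of degree at most $\deg F$ that is coprime to $F$. This polynomial can be taken homogeneous if $F$ is.
* **(L)** A lattice with successive minima $\lambda_i$ has covolume $\asymp\prod\lambda_i$. It has a *reduced basis*, with lengths $\asymp\lambda_i$, in which the $i$th coordinate of a vector $v$ is $O(|v|/\lambda_i)$. Thus a coset has $O(\prod(1+B/\lambda_i))$ points in a ball of radius $B$.
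* **(P)** Let $X\subset\mathbb P^N$ be geometrically integral of dimension $m$ and degree $d\ge2$. There are linear forms $x_0,\dots,x_m,y$ with bounded integer coefficients such that $x:X\to\mathbb P^m$ is finite and $(y:x)$ maps $X$ birationally onto a hypersurface of degree $d$ (see [BHS]). If $X$ is not geometrically integral, its rational points lie in a proper closed subset of bounded degree.

## 2. The determinant method in all dimensions

Fix $A$ and a set $S\subset\mathbb Q^N$ of points $a$ with $H(1:a)\le B^A$.

Let $Z\subset\mathbb A^N$ be geometrically integral of dimension $k\ge1$, and let $V$ be a finite-dimensional space of regular functions on $Z$. At a smooth geometric point $a$, extend scalars and put
$$\nu_a(V)=\sum_{l\ge1}\dim\{\phi\in V:\operatorname{ord}_a\phi\ge l\}.$$
This is upper semicontinuous in $a$. Let $\nu(V)$ be its generic, and hence minimal, value. Vanishing to order $l$ imposes at most $\binom{l+k-1}{k}$ conditions. Hence, as $s=\dim V\to\infty$,
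$$\nu(V)\ge\Big(\frac{k}{k+1}+o(1)\Big)s\,(k!\,s)^{1/k}.\tag{1}$$

Fix a constant $K$, on which implied constants may depend. Call $Z$ *$\theta$-good* if there are monomials $\phi_1,\dots,\phi_s$ of degree at most $K$, with $s\ge2$, that are linearly independent on $Z$ and have the following property. For all $a_1,\dots,a_s\in S\cap Z$, the numerator of $\det(\phi_j(a_i))$ has absolute value at most $s!B^{\theta\nu}$, where $\nu=\nu(\langle\phi_j\rangle)$.

Let $P$ be a positive integer. A variety $Z$ has *complexity at most $P$* if it is an irreducible component of the zero set of some polynomials of degree at most $P$. It is *$P$-dense* if every polynomial of degree at most $P$ vanishing on $S\cap Z$ vanishes on $Z$.

**Proposition 2.1.** *Let $Z$ have dimension $k\ge1$ and complexity at most $P$, where $P\ge B^\theta$. Suppose that $Z$ is $\theta$-good or is not geometrically integral. Then some polynomial of degree $O(P(\log B)^{k+1})$ vanishes on $S\cap Z$ but not on $Z$.*

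No bound on the degree or height of $Z$ is assumed. Put $r=N-k$ and $L=\mathbb Q(Z)$. We need two lemmas. The first is a case of the interpolation theorem of Chardin and Philippon [CP].

**Lemma 2.2.** *Let $(t,z)\in\mathbb A^k\times\mathbb A^r$ be linear coordinates, with $t$ a transcendence basis of $L$. Then the monomials in $z$ of degree at most $NP$ span $L$ over $\mathbb Q(t)$.*

*Proof.* Over $\Omega=\overline{\mathbb Q(t)}$, the generic fibre of $Z$ consists of distinct points $w\in\Omega^r$. They are isolated zeros of $r$ general linear combinations $G_1,\dots,G_r$ of the defining polynomials. Write
$$G_i(z)-G_i(u)=\sum_j a_{ij}(z,u)(z_j-u_j),\qquad \deg a_{ij}<P,$$
and put $\Delta=\det(a_{ij})$.

Fix $w$, and let $\mathcal O$ be the local ring of $\Omega[z]/(G_1,\dots,G_r)$ at $w$. By Wiebe's theorem [BrH, §2.3], $\Delta(z,w)$ generates the socle of $\mathcal O$, so it is nonzero. For another point $w'$, Cramer's rule shows that each $z_j-w'_j$ annihilates $\Delta(z,w')$. Hence $\Delta(z,w')=0$ in $\mathcal O$.

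Choose a linear map $\lambda:\mathcal O\to\Omega$ with $\lambda(\Delta(z,w))=1$. The polynomial $u\mapsto\lambda(\Delta(z,u))$ has degree at most $NP$. It equals $1$ at $w$ and vanishes at the other points. This proves the lemma. ∎

**Lemma 2.3.** *There is an integer $C=C(N)$ with the following property. If $Z$ is $CP$-dense, then $I(Z)$ contains integer polynomials $F_1,\dots,F_r$ with $\deg F_i\le CP$ and $\log\|F_i\|\ll P\log B$, whose differentials are independent at the generic point of $Z$.*

*Proof.* Assume $r\ge1$. Put $M=CP$ and $I=I(Z)_{\le M}$. Let $h$ be the codimension of $I$ among polynomials of degree at most $M$. Chardin's bound [Ch] states that $h\le E\binom{M+k}{k}$, where $E=\deg Z$.

By density, $I$ is the kernel of evaluation at $h$ points of $S$. Clearing denominators gives an integer matrix $\mathcal A$ of rank $h$, with entries at most $B^{AM}$. The Bombieri–Vaaler theorem [BV] gives a basis of $I$, consisting of integer polynomials, with
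$$\prod\|F\|\le\sqrt{\det\mathcal A\mathcal A^{T}}\le e^{h\Lambda},\qquad\text{where }0<\Lambda\ll M\log B.$$
The basis elements with $\log\|F\|\le3\Lambda$ span a subspace $I'\subset I$ of codimension at most $h/3$.

Suppose that their differentials have generic rank less than $r$. Choose linear coordinates $(t,z)$ with $[L:\mathbb Q(t)]=E$. There is then a nonzero $v\in L^r$ such that the derivation
$$v(F)=\sum_j v_j\,(\partial F/\partial z_j)|_Z$$
kills $I'$. Thus $\dim_{\mathbb Q}v(I)\le h/3$.

Consider the $\mathbb Q(t)$-algebra homomorphism
$$\psi:\mathbb Q(t)[z]\to L[\epsilon]/(\epsilon^2),\qquad F\mapsto F|_Z+\epsilon\, v(F).$$
By Lemma 2.2, the kernel of $\mathbb Q(t)[z]\to L$ is generated in degree at most $NP+1$. As $L/\mathbb Q(t)$ is separable, one of these generators has $v(F)\ne0$. Hence the monomials in $z$ of degree at most $2NP+1$ span the $2E$-dimensional target of $\psi$.

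Choose a basis among these monomials and multiply it by monomials in $t$. For large $C$ this gives
$$h+\dim_{\mathbb Q} v(I)\ge 2E\binom{M-2NP-1+k}{k}\ge\frac32E\binom{M+k}{k}\ge\frac32h,$$
a contradiction. ∎

*Proof of Proposition 2.1.* We may assume that $S\subset Z$ and that $Z$ is $CP$-dense. Take $F_1,\dots,F_r$ from Lemma 2.3. Split the original coordinates as $(t,z)$ so that $J=\det(\partial F_i/\partial z_j)$ does not vanish on $Z$. At any point of $Z$ with $J\ne0$, the variety $Z$ is smooth and agrees locally with $\{F_1=\dots=F_r=0\}$. If $Z$ is not geometrically integral, it has no smooth rational point, and $J$ is the required polynomial. So assume that $Z$ is $\theta$-good.

*Step 1: a Wronskian.* Let $\partial_1,\dots,\partial_k$ be the derivations of $\mathbb Z[t,z,1/J]$ with $\partial_it_j=\delta_{ij}$ and $\partial_iF_j=0$. They induce $\partial/\partial t_i$ on $L$, whose field of constants is $\mathbb Q$. Hence some generalized Wronskian $\det(\partial^{\alpha_i}\phi_j)$, with all $|\alpha_i|<s$, is nonzero on $Z$. Multiplying by a bounded power of $J$ gives an integer polynomial $W\notin I(Z)$, divisible by $J$, with
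$$\deg W\ll P,\qquad \log\|W\|\ll P\log B.$$

Let $P_1=C_1P\log B$, with $C_1$ large. Call a prime $p\in(P_1,2P_1]$ *admissible* for $a\in S$ if $a\in\mathbb Z_p^N$ and $W(a)\in\mathbb Z_p^\times$. If $W(a)\neq0$, its numerator and the denominators of $a$ have logarithm $O(P\log B)$. Therefore
$$\sum_{p\text{ admissible for }a}\log p\ge P_1/4.\tag{2}$$

*Step 2: counting classes.* For each $p$, divide the points for which $p$ is admissible into classes modulo $p$, and fix a point $a$ in each class. By Hensel's lemma, the germ of $Z$ at $a$ is parametrized by some $\Phi\in\mathbb Z_p[[u_1,\dots,u_k]]^N$, where $u=t-t(a)$. The class lies in $\Phi(p\mathbb Z_p^k)$.

Put $E=[L:\mathbb Q(t)]$. There are at most $Ep^k$ classes. Indeed, lift a given value of $t$ modulo $p$ to a vector in $\mathbb Z_p^k$ with algebraically independent coordinates. Each class above that value gives a different extension to $L$ of the resulting embedding $\mathbb Q(t)\to\mathbb Q_p$.

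*Step 3: a local equation.* The $\mathbb Z_p$-span of the $\phi_j$ has a basis adapted to the order of vanishing at $a$. An element of order $l$ takes values divisible by $p^l$ on the class. So $p^\nu$ divides $\det(\phi_j(a_i))$ for any $s$ points of the class. Since $\nu\ge1$ and $p>s!B^\theta$, these determinants vanish. Thus some combination $g=\sum c_j\phi_j$, with coprime integer coefficients, vanishes on the class.

As $W(a)$ is a unit, $g\circ\Phi$ has a unit coefficient in degree less than $s$. For an integer $\tau\ge1$, consider the ring
$$\mathcal R=\mathbb Z_p[[u]]\big/\big(g\circ\Phi,\ p^\tau,\ (u)^\tau\big).$$
We have $\dim_{\mathbb F_p}\mathcal R/p\mathcal R\le s\tau^{k-1}$, so $|\mathcal R|\le p^{s\tau^k}$. If $G$ is an integer polynomial and $G\circ\Phi=0$ in $\mathcal R$, then $p^\tau$ divides $G$ at every point of the class.

*Step 4: a global equation.* Take $R=\lceil C_2\log B\rceil$ and $\tau=R^{k+1}$. The product of the orders of the rings $\mathcal R$, over all primes and all classes, is $\exp(O(EP_1^{k+1}\tau^k))$.

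By Lemma 2.2, $L$ has a $\mathbb Q(t)$-basis of monomials $\mu_1,\dots,\mu_E$ of degree at most $NP$. Put $D=\lceil C_3P_1R^k\rceil$ and consider the integer polynomials
$$\sum_{i\le E}\ \sum_{|\gamma|\le D}c_{i\gamma}\,\mu_it^\gamma,\qquad 0\le c_{i\gamma}\le e^D.$$
They are distinct on $Z$, and there are at least $\exp(ED^{k+1}/k!)$ of them. If $C_3$ is large, independently of $C_2$, two of them have the same image in every $\mathcal R$. Let $G\notin I(Z)$ be their difference.

Let $a\in S$ with $W(a)\ne0$. By (2), the numerator of $G(a)$ is divisible by an integer of size at least $\exp(P_1R^{k+1}/4)$. Its absolute value is at most $\exp(O(P_1R^k\log B))$. For large $C_2$ this forces $G(a)=0$. So $GW$ is the required polynomial. ∎

**Theorem 2.4.** *Let $X\subset\mathbb A^N$ be a variety of dimension $m$ and bounded degree $d$, containing $S$. Let $0<\theta_m\le\dots\le\theta_1$. Then $S$ is covered by geometrically integral subvarieties of $X$ such that those of dimension $k$ have total degree*
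$$\ll B^{\theta_m+\dots+\theta_{k+1}}(\log B)^{O_m(1)},$$
*and none of dimension $k\ge1$ is $\theta_k$-good.*

*Proof.* By descending induction on $k$, we construct integers $P_k$ and families $\mathcal Z_k$ of $k$-dimensional varieties, *retaining* some varieties as we go. We maintain the following property.

(∗) Every $P_k$-dense variety lies in a member of $\mathcal Z_k$, or in a retained variety of dimension greater than $k$.

Start with $\mathcal Z_m=\{X\}$ and $P_m=\lceil\max(d,B^{\theta_m})\rceil$. Then (∗) holds, because $X$ is cut out by polynomials of degree at most $d$.

Let $Z\in\mathcal Z_k$, with $k\ge1$. Discard $Z$ if it lies in a retained variety of larger dimension. Otherwise retain $Z$ if it is geometrically integral and not $\theta_k$-good. In the remaining case we claim that some polynomial $G_Z$, of degree at most $D_k=C'P_k(\log B)^{k+1}$, vanishes on $S\cap Z$ but not on $Z$. Here $C'$ is a large constant.

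This is clear if $Z$ is not $P_k$-dense. If it is, let $Y\supset Z$ be a component of the zero set of $I(Z)_{\le P_k}$. Then $Y$ is also $P_k$-dense, and it lies in no retained variety of dimension greater than $k$. By (∗), $Y=Z$. So $Z$ has complexity at most $P_k$, and Proposition 2.1 proves the claim.

Let $\mathcal Z_{k-1}$ consist of the components of the sets $Z\cap\{G_Z=0\}$. Put $P_{k-1}=\lceil\max(D_k,B^{\theta_{k-1}})\rceil$, where $\theta_0=\theta_1$. On any $P_{k-1}$-dense subvariety of $Z$ the polynomial $G_Z$ vanishes, so (∗) persists.

Finally, retain the rational points in $\mathcal Z_0$. Each point of $S$ is $P_0$-dense, so $S$ is covered. Bézout's theorem gives the degree bounds. ∎

### Criteria for goodness

Write the coordinates as $(x,y)\in\mathbb A^n\times\mathbb A^1$, and let $\pi(x,y)=x$. For geometrically integral $Z$ that is finite over $\pi(Z)$, put
$$\delta(Z)=\deg\pi(Z)\cdot\deg\big(Z\to\pi(Z)\big).$$
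In the *rational setting*, all points of $S$ satisfy $H(1:x)\le B$. In the *integral setting*, they satisfy $x\in\mathbb Z^n$ and $|x|\le B$. In both settings, $y$ may have height up to $B^A$.

**Lemma 2.5.** *Let $\dim Z=k\ge1$, and let $\delta\le\delta(Z)$ be a bounded positive integer. For $K$ large, independently of $Z$, the variety $Z$ is $\theta$-good in each of the following cases.*

*(a) In the rational setting, if $\theta>\frac{k+1}k\delta^{-1/k}$.*

*(b) In the integral setting, if $\theta>\delta^{-1/k}$.*

*(c) In the integral setting, if $\theta>\frac k{k+1}$ and one of the following holds: $\pi(Z)$ is a quadric; or $\pi(Z)$ is linear and $Z$ is defined over it by a polynomial of total degree $2$, monic of degree $2$ in $y$.*

*Proof.* There are linear forms $t_1,\dots,t_k,w$ on $\pi(Z)$ such that $w$ has degree $\deg\pi(Z)$ over $\mathbb Q(t)$. Also $y$ generates $\mathbb Q(Z)$ over $\mathbb Q(\pi(Z))$. Hence the monomials $x^\alpha y^i$ with $|\alpha|\le j$ and $i<\delta$ span a space of dimension at least $(\delta-o(1))j^k/k!$ on $Z$, uniformly in $Z$.

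Choose $s$ independent monomials of this kind greedily, in order of $|\alpha|$. The $l$th has $|\alpha|\le(1+o(1))(k!\,l/\delta)^{1/k}$. The numerator of the determinant is at most $s!B^{s\max|\alpha|+O(s)}$ in the rational setting, and at most $s!B^{\sum|\alpha|+O(s)}$ in the integral setting. Comparing with (1) for large $s$ proves (a) and (b).

For (c), let $V$ be the space of polynomials of degree at most $j$ on the quadric. A greedy basis of monomials $x^\alpha y^i$, with $i\le1$, has $\sum|\alpha|\le(\frac k{k+1}+o(1))j\dim V$.

At a general point, choose affine coordinates in which the quadric is $z_0=q(z_0,\dots,z_k)$, where the quadratic form $q$ contains the term $z_k^2$. The monomials of degree at most $j$ that have degree at most $1$ in $z_k$ form a basis of $V$. In this basis each of $z_0,\dots,z_{k-1}$ has mean exponent asymptotic to $j/(k+1)$. Since $z_0$ vanishes to order at least $2$, we get $\nu(V)\ge(1+o(1))j\dim V$. This proves (c). ∎

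*Proof of Theorem 3.* Apply Theorem 2.4 and Lemma 2.5(a) in each standard affine chart, with $y=0$ and all $\theta_k=\theta$. ∎

**Corollary 2.6.**

*(i) Let $g\in\mathbb Z[y,x_1,\dots,x_n]$ be absolutely irreducible of bounded degree, monic of degree at least $2$ in $y$, with $\|g\|\le B^{O(1)}$. In a cube of side $B$ at distance at most $B^{O(1)}$ from the origin, only $O(B^{n-c})$ integer points $x$ give $g(\cdot,x)$ an integer root. Here $c=c(n)>0$.*

*(ii) Let $Z$ be a curve of bounded degree with $\delta(Z)\ge\delta$, and let $T\le B^{O(1)}$. Then $Z$ has $O(T^{2/\delta}B^\varepsilon)$ rational points with $H(1:x)\le T$ and $H(y)\le B^{O(1)}$.*

*Proof.* For (i), translate the cube and apply Proposition 2.1 and Lemma 2.5(b) with $2^{-1/n}<\theta<1$. Then use Bézout's theorem and (T). Part (ii) is trivial if $T$ is at most a sufficiently small power of $B$. Otherwise apply Proposition 2.1 and Lemma 2.5(a) with $T$ in place of $B$. ∎

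## 3. Degree at least three

Let $n=m+1\ge2$ and $x=(x_0,\dots,x_m)$. Consider polynomials
$$f=y^d+f_1(x)y^{d-1}+\dots+f_d(x)\in\mathbb Z[y,x],\qquad f_i\text{ a form of degree }ei.\tag{3}$$
Call $f$ a *cover* if it is absolutely irreducible and either $d=3$, or $e=1$ and $d\ge3$. Put
$$S_f(B)=\{x\in\mathbb Z^n:\ |x|\le B,\ f(y,x)=0\text{ for some }y\in\mathbb Z\}.$$
We assume that $\|f\|\le B^A$, so that these roots satisfy $|y|\le B^{O(1)}$.

An affine subspace $\Lambda\subset\mathbb A^n$ is *split* if $f|_\Lambda$ has a root in $\overline{\mathbb Q}[\Lambda]$. It is *$\mathbb Q$-split* if it is rational and there is a root in $\mathbb Q[\Lambda]$. *Hyperplanes* pass through the origin, and their height is that of their equation. By (L), a hyperplane of height $H$ contains
$$O(B^{n-1}/H+B^{n-2})\tag{4}$$
integer points with $|x|\le B$.

**Proposition 3.1.** *Let $0<\kappa<1$. There is $\eta=\eta(n,d,e,A,\kappa)>0$ such that, for every cover $f$ with $\|f\|\le B^A$, all but $O(B^{n-1-\eta})$ points of $S_f(B)$ lie on $\mathbb Q$-split hyperplanes of height at most $B^\kappa$.*

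We prove this by induction on $n$, for all $d,e,A,\kappa$ simultaneously.

### 3.1. Hyperplanes and hypersurfaces

For $u\ne0$, let $V_u$ be the set of $x$ for which the line $x+tu$ is split. Multiplication of monic polynomials is a proper map. So having a polynomial root is a closed condition, as is splitting completely into such roots. Thus $V_u$ is a closed cone defined by equations of bounded degree. Call $u$ a *vertex* if $V_u=\mathbb A^n$.

**Lemma 3.2.** *For a cover $f$, there is a rational $2$-dimensional subspace $\Pi$ of bounded height on which $f$ is absolutely irreducible. Every split hyperplane meets $\Pi$ in a line, and each line arises from $O(1)$ split hyperplanes. For $T\le B^{O(1)}$, there are $O(T^{2/3}B^\varepsilon)$ $\mathbb Q$-split hyperplanes of height at most $T$.*

*Proof.* Bertini's theorem gives $\Pi$, since the preimage of a general line under a dominant map from a geometrically integral variety is geometrically integral [J, Théorème 6.3].

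No split hyperplane contains $\Pi$. Moreover $\Pi$ contains no vertex, since a root on a line of $\Pi$ missing the origin would homogenize to a root on $\Pi$. The split hyperplanes through a nonzero $u\in\Pi$ all lie in $V_u\ne\mathbb A^n$, so there are $O(1)$ of them.

A $\mathbb Q$-split hyperplane of height at most $T$ meets $\Pi$ in a line of height $O(T)$, on which $f$ has a rational root. Now apply Corollary 2.6(ii). ∎

In particular, by (4) and dyadic summation, the $\mathbb Q$-split hyperplanes with height in $(B^\kappa,B]$ contain
$$O(B^{n-1-\kappa/4})\tag{5}$$
points with $|x|\le B$. For $n=2$, every nonzero point of $S_f(B)$ spans a $\mathbb Q$-split hyperplane of height at most $B$. So (5) proves Proposition 3.1 for $n=2$.

**Lemma 3.3.** *Assume Proposition 3.1 in $n$ variables.*

*(i) Let $f$ as in (3) be irreducible over $\mathbb Q$, with $d=3$, or with $e=1$ and $d\ge2$. Then $|S_f(B)|\ll B^{n-1+\varepsilon}$.*

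*(ii) The affine cone over a non-linear projective variety of dimension $n-1$ and bounded degree has $O(B^{n-1+\varepsilon})$ integer points with $|x|\le B$.*

*Proof.* (i) If $f$ is not absolutely irreducible, its discriminant vanishes on $S_f(B)$, and (T) applies. If $f$ is a cover, use Proposition 3.1 with small $\kappa$.

The remaining case reduces to $y^2=q(x)$, with $q$ a quadratic form of rank at least $2$. Choose a bounded primitive $w$ with $q(w)\ne0$, and cover the integer points of the cube by $O(B^{n-1})$ lines $x+tw$. Completing the square in $t$ gives an equation $X^2-q(w)Y^2=D(x)$. Here $D$ is a nonzero form that is constant on each line. When $D(x)\ne0$, there are $O(B^\varepsilon)$ solutions of size at most $B^{O(1)}$ [VW, Lemma 3.5]. The points with $D(x)=0$ are handled by (T).

(ii) By (P), (H) and (T), we may assume that we have a geometrically integral hypersurface $F(y,x)=0$ of degree $d$, with $\|F\|\le B^{O(1)}$ and with $y^d$-coefficient $a\ne0$. Apply (i) to $a^{d-1}F(y/a,x)$. ∎

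From now on $n\ge3$, and Proposition 3.1 is assumed in $n-1$ variables.

**Lemma 3.4.** *Let $\gamma<1$. The conclusion of Proposition 3.1 holds for the points of $S_f(B)$ lying on any given $O(B^\gamma)$ conical hypersurfaces of bounded degree.*

*Proof.* We may assume the hypersurfaces are irreducible over $\mathbb Q$. A non-linear one contributes $O(B^{n-2+\varepsilon})$, by Lemma 3.3(ii). A hyperplane of height greater than $B$ contributes $O(B^{n-2})$, by (4).

Consider a hyperplane of height at most $B$ that is not $\mathbb Q$-split. Eliminate one variable and rescale $y$ to clear denominators. Lemma 3.3(i) then applies to every irreducible factor, giving $O(B^{n-2+\varepsilon})$ points.

These cases contribute $O(B^{n-2+\gamma+\varepsilon})$ in total. The $\mathbb Q$-split hyperplanes of height at most $B$ are handled by (5). ∎

So it suffices to cover all but $O(B^{n-1-\eta})$ points of $S_f(B)$ by $O(B^\gamma)$ conical hypersurfaces of bounded degree, with $\gamma<1$.

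### 3.2. Small dimension

Let $X^0=\{f(y,1,x_1,\dots,x_m)=0\}$. Suppose that $m=2$, or that $m=3$ and the split lines in $\{x_0=1\}$ are not Zariski dense. In the latter case these lines lie in one surface of bounded degree.

Set aside the hyperplane $x_0=0$, and sort the points of $S_f(B)$ by their projective height, in dyadic ranges $(T/2,T]$. Each projective point has $O(B/T)$ integer representatives. The ranges with $T\le B^{1/5}$ contribute $O(B^{1+m/5})$.

For larger $T$, apply Theorem 2.4 to $X^0$ in the rational setting, with $T$ in place of $B$ and all $\theta_k=0.93$. We have $\frac{k+1}k3^{-1/k}<0.93$ for $k\le3$. So by Lemma 2.5(a), every covering variety of positive dimension has $\delta(Z)\le2$, and in particular is not $X^0$. We obtain:

* $O(T^{0.93+\varepsilon})$ varieties of dimension $m-1$, which give hypersurfaces of degree at most $2$;
* $O(T^{0.93m+\varepsilon})$ points;
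* if $m=3$, also $O(T^{1.86+\varepsilon})$ curves.

A curve with $\delta(Z)=1$ lies over a split line, and hence over the fixed surface. A curve with $\delta(Z)=2$ contributes $O(TB^\varepsilon)$ projective points, by Corollary 2.6(ii).

Summing over $T$ gives $O(B^{0.94})$ hypersurfaces and $O(B^{m-0.1})$ further points of $S_f(B)$. Lemma 3.4 completes this case.

### 3.3. A short vertex

Suppose that $n\ge4$ and that there is a primitive integer vertex $u$ with $|u|\le B^{1/3}$.

The orthogonal projection of $\mathbb Z^n$ to $u^\perp$ has covolume $\asymp1/|u|$, and its successive minima are at most $1$. Let $z=(z_1,\dots,z_{n-1})$ be coordinates in a reduced basis. By (L), the cube $|x|\le B$ maps into a box $|z_i|\le B_i$, where after relabelling
$$B\le B_1\le\dots\le B_{n-1},\qquad\prod_i B_i\asymp|u|B^{n-1}.$$
Each $z$ has $O(B/|u|)$ integer preimages in the cube.

Lift the basis to vectors $b_i\in\mathbb Z^n$ of size $O(|u|)$. Adding bounded multiples of $u$, we can ensure that the discriminant of $f$ is not identically zero on their span. Put $g(y,z)=f(y,\sum z_ib_i)$.

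We claim that $g$ is a cover. Over $\Bbbk=\overline{\mathbb Q}(z)$, the polynomial $f(y,\sum z_ib_i+tu)$ is irreducible, and it has a root in $\overline\Bbbk[t]$. So all its roots lie in $\overline\Bbbk[t]$, and they are conjugate over $\Bbbk$. Their values at $t=0$ are distinct and conjugate. This proves the claim.

It also follows that $f$ splits completely on every line parallel to $u$. Suppose that $f(\cdot,x)$ has a simple integer root. The unique polynomial root through it on the line $x+tu$ is Galois invariant, so it has rational coefficients. Hence $g(\cdot,z)$ has a rational, and therefore integer, root. We add the discriminant of $f$ to our list of hypersurfaces. It remains to consider the points $z$ of the box at which $g$ has an integer root.

Put $V'=B_2\cdots B_{n-1}\ll|u|B^{n-2}$, and let $c=c(n-2)$ be as in Corollary 2.6(i). Add the hyperplane $z_1=0$ to the list. For fixed $z_1\ne0$ the polynomial $g$ is absolutely irreducible. Splitting into cubes of side $B$, we see that the range $0<|z_1|\le B^{c/2}$ contributes $O(B^{-c/2}V')$ points $z$.

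Now consider a dyadic range $T/2<|z_1|\le T$, with $B^{c/2}\le T\ll B_1$. For each $z$ there are integers $a_i\ll B_i/T$ such that $|z_i-a_iz_1|\le T$ for $i\ge2$. So this range is covered by $O(V'/T^{n-2})$ sheared cubes.

Apply Proposition 3.1 in $n-1$ variables, with $\kappa=1/2$, to each sheared cube. In total there are $O(T^{-\eta}V')$ exceptional points. The other points lie on $\mathbb Q$-split hyperplanes for $g$. In the coordinates $z$, these have height
$$\ll T^{1/2}B_{n-1}/T\ll B|u|\le B^{4/3}.$$
By Lemma 3.2 there are only $O(B^{8/9+\varepsilon})$ such hyperplanes altogether.

Pulling back to $\mathbb Z^n$ gives $O(B^{8/9+\varepsilon})$ hypersurfaces and $O(B^{n-1-\eta'})$ exceptional points, for some $\eta'>0$. Lemma 3.4 completes this case.

### 3.4. The main case

We may now assume that there is no primitive integer vertex with $|u|\le B^{1/3}$. We may also assume that either $m\ge4$, or $m=3$ and the split lines in $\{x_0=1\}$ are Zariski dense. We work in the integral setting on $\widehat X=\{f=0\}\subset\mathbb A^{n+1}$.

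**Lemma 3.5.** *There is $\sigma=\sigma(n)>0$ such that $\widehat X$ is $(1-1/n-2\sigma)$-good, for $K$ large independently of $f$.*

*Proof.* Let $V_j$ be the space of functions on $X^0$ spanned by the monomials $x^\alpha y^i$ with $i\le2$ and $|\alpha|+ei\le j$. Then $\dim V_j\sim3j^m/m!$. We first show that
$$\nu(V_j)\ge(\beta+o(1))\,j\dim V_j\qquad\text{for some }\beta>1+\frac1{m(m+1)}.\tag{6}$$

For $m\ge4$, (1) gives $\beta=\frac m{m+1}3^{1/m}$, so we need $3^{1/m}>1+1/m+1/m^2$. For $m=4$ this says $(21/16)^4<3$, which is true. For $m\ge5$ it follows from $3^{1/m}>1+1.098/m+0.6/m^2$.

Let $m=3$. Split lines together with their roots form an algebraic family. By assumption, some component $Y$ of this family gives a dominant map $Y\times\mathbb A^1\to X^0$. Along the second factor, $x$ is linear and $y$ has degree at most $e$. At a general point this map is a submersion, and it is immersive along that factor.

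Restricting to a suitable two-dimensional germ in $Y$ gives local analytic coordinates $(t,z_1,z_2)$ on $X^0$. In them, every element of $V_j$ is a polynomial of degree at most $j$ in $t$. So for $l\ll j$, vanishing to order $l$ imposes at most $\frac16\big(l^3-(l-j)_+^3\big)+O(j^2)$ conditions on $V_j$. Summing over $l\le1.45j$ gives (6) with
$$3\beta=\int_0^{1.45}\big(3-\tau^3+(\tau-1)_+^3\big)\,d\tau=3.255125>\frac{13}{4}.$$

Now identify $\widehat X\cap\{x_0\ne0\}$ with $\mathbb G_m\times X^0$. The space $\mathcal V=\bigoplus_{j\le j_0}x_0^jV_j$ has a basis of monomials. The corresponding determinants are at most $s!B^{(1+o(1))\sum_j j\dim V_j}$ as $j_0\to\infty$.

Fix a general point $(\lambda,a)$. Choose a basis $\{\phi\}$ of $V_{j_0}$ adapted both to the filtration $V_0\subset V_1\subset\cdots$ and to the order of vanishing at $a$. Let $j(\phi)$ be the least $j$ with $\phi\in V_j$. The functions
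$$x_0^{j(\phi)}(x_0-\lambda)^{j-j(\phi)}\phi,\qquad j(\phi)\le j\le j_0,$$
form a basis of $\mathcal V$. Adding their orders of vanishing gives
$$\nu(\mathcal V)\ge\sum_{j\le j_0}\Big(\nu(V_j)+\sum_{i<j}\dim V_i\Big)\ge\Big(\beta+\frac1{m+1}+o(1)\Big)\sum_{j\le j_0}j\dim V_j.$$
By (6), $\beta+\frac1{m+1}>1+\frac1m=(1-1/n)^{-1}$. This proves the lemma. ∎

Apply Theorem 2.4 to $\widehat X$ with
$$\theta_n=1-\frac1n-2\sigma,\qquad\theta_k=1-\frac1n+\frac\sigma n\quad(k<n).$$
For $1\le k<n$ we have $\theta_k>3^{-1/k}$, because $(1+1/m)^m<3$. We also have $\theta_k>k/(k+1)$.

Let $Z$ be a covering variety of positive dimension. By Lemma 3.5, $Z\ne\widehat X$. By Lemma 2.5(b) and (c), $\delta(Z)\le2$ and $\pi(Z)$ is an affine subspace. If $\delta(Z)=1$, this subspace is split. If $\delta(Z)=2$, then $f$ has a factor of degree $2$ in $y$ on it. Lemma 2.5(c) excludes this when $e=1$. When $d=3$ the cofactor is linear, so the subspace is again split.

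Thus $S_f(B)$ is covered by rational affine subspaces of dimensions $0\le k<n$, which are split when $k\ge1$. The number of dimension $k$ is
$$O\big(B^{(1-1/n)(n-k)-\sigma}\big).$$

Put $U=B^{(1-\sigma/2)/n}$. Suppose that a $k$-dimensional subspace is parallel to no nonzero integer vector $u$ with $|u|\le U$. By (L), it contains $O((B/U)^k)$ integer points of the cube. All such subspaces together contribute $O(B^{n-1-\sigma/2})$.

Each remaining subspace lies in $V_u$ for some primitive $u$ with $|u|\le U\le B^{1/3}$. This $u$ is not a vertex, so $V_u$ lies in a conical hypersurface of bounded degree. There are $O(U^n)=O(B^{1-\sigma/2})$ choices of $u$. Lemma 3.4 now completes the proof of Proposition 3.1. ∎

### 3.5. Proof of Theorem 2

The function field of $X$ is generated by a root of $f(y,1,x_1,\dots,x_m)$, for some irreducible $f$ as in (3) with $d=3$. Outside a proper closed subset of $\mathbb P^m$, the points to be counted have representatives in $S_f(B)$ (compare [Br, Lemma 3]). The closed subset contributes $O_\pi(B^m)$, by (T). So does $S_f(B)$ if $f$ is not absolutely irreducible.

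Otherwise $f$ is a cover, and we may assume that $B\ge\|f\|$. By Lemma 3.2, applied with $\max(T,\|f\|,2)$ in place of $B$, there are $O_f(T^{3/4})$ $\mathbb Q$-split hyperplanes of height at most $T$. So their reciprocal heights have a finite sum. Proposition 3.1 and (4) give $|S_f(B)|\ll_fB^m$. ∎

### 3.6. Proof of Theorem 1 for $d\ge3$

For $m=1$, Theorem 3 gives $N(X,B)\ll B^{2/3+\varepsilon}$, and the last assertion is trivial. Let $m\ge2$.

A subvariety of bounded degree and dimension at most $m-1$ contributes $O(B^{m-1+\varepsilon})$ points, unless it is an $(m-1)$-plane. This follows from Lemma 3.3(ii) and (T). An $(m-1)$-plane contributes $O(B^m)$. So the theorem holds if the points lie in a proper closed subset of bounded degree.

By (P) and (H), we may therefore assume that $X$ is geometrically integral and projects to a hypersurface $F(y,x)=0$ with $\|F\|\le B^{O(1)}$. Rescaling $y$ gives a cover $f$ with $e=1$. Apply Proposition 3.1 with $\kappa=1/2$, together with Lemma 3.2. All but $O(B^{m-\eta})$ of our points lie on $O(B^{1/2})$ hyperplane sections of $X$. The non-linear components of these sections contribute $O(B^{m-1/2+\varepsilon})$. This proves the last assertion of Theorem 1.

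It remains to count points on the $O(B^{1/2})$ linear components $\Lambda$. Each projects isomorphically to a split hyperplane. With $\Pi$ as in Lemma 3.2, the image of $\Lambda$ in $(y,x)$-space meets $\mathbb Q\oplus\Pi$ in a line. Let $P_\Lambda$ be a primitive integer vector spanning this line. Each vector arises from $O(1)$ components $\Lambda$.

The integer points $(y,x)$ of size $O(B)$ lie in $O(B^{m-1})$ cosets of $\mathbb Q\oplus\Pi$. Hence
$$N(\Lambda,B)\ll B^{m-1}(1+B/|P_\Lambda|).$$
The $P_\Lambda$ lie on the plane curve $F|_{\mathbb Q\oplus\Pi}=0$, which is geometrically integral of degree $d\ge3$. By Theorem 3, it has $O(T^{3/4})$ rational points of height at most $T$. So $\sum_\Lambda|P_\Lambda|^{-1}\ll1$, and the total is $O(B^m)$. ∎

## 4. Quadrics

Let $Q$ be a primitive nonsingular integral quadratic form in $r\ge3$ variables, and put $b(x,x')=Q(x+x')-Q(x)-Q(x')$. Call a set of nonzero zeros of $Q$ *separated* if $r\ge5$, or if no two distinct members are orthogonal.

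**Proposition 4.1.** *Suppose that $\|Q\|\le B^A$ and that $\xi\in\mathbb Q^r$ has common denominator at most $(2\|Q\|)^A$. A separated set $S\subset\xi+\mathbb Z^r$ that lies in a ball of radius $B$ has $O_{r,A}(B^{r-2})$ elements.*

*Proof.* Choose a prime $p\ll\log(3\|Q\|)$ that exceeds a large constant depending on $r$ and divides neither $2\det b$ nor the denominator of $\xi$. Assume first that all points of $S$ are primitive in $\mathbb Z_p^r$.

*Step 1: a tree of lattices.* We consider lattices $L\subset\mathbb Q^r$ of covolume $1$ that agree with $\mathbb Z^r$ away from $p$, and for which $b$ is unimodular on $L_p=L\otimes\mathbb Z_p$. Given an isotropic line $\ell\subset L/pL$, lift it to an isotropic vector $v$ and write
$$L_p=\mathbb Z_pv\oplus\mathbb Z_pv^*\oplus M,$$
where $v^*$ is isotropic, $b(v,v^*)=1$, and $M$ is orthogonal to both. The *Kneser neighbour* $L'$ along $\ell$ is the lattice of the same kind with
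$$L'_p=\mathbb Z_p\,v/p\oplus\mathbb Z_p\,pv^*\oplus M.$$

Suppose that a zero $x=\alpha v+\gamma v^*+w\in L_p$ reduces to a generator of $\ell$. Then $\alpha$ is a unit and $p\mid w$, so $\alpha\gamma+Q(w)=0$ gives $p^2\mid\gamma$. Hence $x/p\in L'_p$, and $b(x/p,pv^*)$ is a unit.

Form a tree with root $\mathbb Z^r$. The children of the root are all its neighbours. The children of $L'$ are its neighbours along the $p^{r-2}$ isotropic lines that are not orthogonal to $pv^*$. There are $\asymp p^{j(r-2)}$ nodes at depth $j$.

Each $x\in S$ determines a path in the tree, with $x/p^j\in L_p$ for the node $L$ at depth $j$. The set $S_L$ of these points $x/p^j$ lies in one coset of $L$, and in a ball of radius $B/p^j$.

*Step 2: a moment bound.* For a rational subspace $W$, put $a_W(L)=\operatorname{covol}(W\cap L)^{-1}$, with $a_0=1$. Let $\alpha(L)=\max_Wa_W(L)$. Put $s=7/8$ if $r\le4$, and $s=3/2$ if $r\ge5$. We claim that at every depth,
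$$\text{the mean of }\alpha(L)^s\text{ is }\ll p^{O(1)}.\tag{7}$$

Let $W$ be proper and nonzero, and let $\overline W$ be the reduction of $W\cap L$ modulo $p$. Compare $L$ and $L'$ with $L\cap L'$, which has index $p$ in each. This shows that $a_W(L')/a_W(L)\in\{p^{-1},1,p\}$. The ratio is $p^{-1}$ unless $\ell\subset\overline W$ or $\ell\subset\overline W^\perp$, which happens for a proportion $O(p^{-1})$ of the children.

The ratio is $p$ only if $\ell$ lies in the totally isotropic space $\overline W\cap\overline W^\perp$, of dimension at most $r/2$. This happens for a proportion $O(p^{-1})$ of the children if $r\le4$, and $O(p^{-2})$ if $r\ge5$. So the mean of $a_W(L')^s$ over the children is $\ll p^{-1/8}a_W(L)^s$.

For $\dim W=i$, put $\varphi_W=p^{-2i(r-i)}a_W$, and let $\Phi=\max_W\varphi_W$. The standard inequality $a_Wa_{W'}\le a_{W\cap W'}a_{W+W'}$ gives $\varphi_W\varphi_{W'}\le p^{-4}\Phi^2$ whenever neither subspace contains the other. So the subspaces with $\varphi_W(L)>p^{-2}\Phi(L)$ form a chain, with at most $r+1$ members. All other subspaces satisfy $\varphi_W(L')\le\Phi(L)/p$.

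The two trivial subspaces have $\varphi_W=1$. So the mean of $\Phi(L')^s$ over the children is at most
$$1+O(p^{-1/8})\Phi(L)^s\le1+\tfrac12\Phi(L)^s.$$
Since $\Phi(\mathbb Z^r)=1$ and $\alpha\le p^{r^2}\Phi$, the claim (7) follows.

*Step 3: terminal nodes.* Let $j_1$ be least with $p^{j_1}\ge B$, and let $L$ have depth $j_1$. By (L),
$$|S_L|\ll\prod_i\max(1,\lambda_i^{-1})\ll\alpha(L).$$
If $r\le4$, a line contains at most two points of $S_L$, since three collinear zeros are mutually orthogonal. We may then omit the largest factor, which gives $|S_L|\ll\alpha(L)^{3/4}$. In all cases
$$|S_L|\ll\alpha(L)^{6s/7}.\tag{8}$$

*Step 4: a saving from $\|Q\|$.* Put $R=\|Q\|^\omega\le B$, with $\omega>0$ small, and put $\rho=1/(8r)$. Let $j_0\le j_1$ be least with $B/p^{j_0}\le R$. Call a node $L$ at depth $j_0$ *tame* if $\alpha(L)\le R^\rho$.

By (7), the proportion of nodes at depth $j_0$ that are not tame is $\ll p^{O(1)}R^{-\rho s}$. By (7), (8) and Hölder's inequality, their descendants at depth $j_1$ account for $\ll p^{O(1)}B^{r-2}R^{-\rho s/7}$ points of $S$.

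For tame $L$, we claim that $|S_L|\ll R^{r-9/4}$. This is trivial if $\|Q\|$ is bounded, so assume it is large. We have $\lambda_1\ge R^{-\rho}$. In a reduced basis of $L$, the form $Q$ therefore becomes a primitive integral form $Q_L$ with $\|Q_L\|\gg\|Q\|R^{-2\rho}$.

After translation by one of its points, $S_L$ consists of integer zeros, of size $O(R^{1+\rho})$, of an irreducible quadratic polynomial with quadratic part $Q_L$. If $\omega$ is small, the first alternative in (H) is impossible. So $S_L$ lies in an algebraic set of dimension at most $r-2$ and degree at most $4$, contained in the quadric.

Pila [P] proved that a non-linear affine variety of dimension $k$ and bounded degree has $O(T^{k-1/2+\varepsilon})$ integer points of size at most $T$. This gives the claimed bound on the non-linear components. A linear component of dimension $r-2$ spans a totally isotropic space. So it occurs only if $r\le4$, and then it contains at most one point of $S_L$. The claim follows.

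The tame nodes thus account for $\ll(pB/R)^{r-2}R^{r-9/4}$ points. Altogether, for some $c>0$,
$$|S|\ll p^{O(1)}\|Q\|^{-c}B^{r-2}\ll B^{r-2}.$$

*Step 5: imprimitive points.* The points exactly divisible by $p^i$ in $\mathbb Z_p^r$ become, after division by $p^i$, a set of the kind just treated. They lie in one coset of $\mathbb Z^r$ and in a ball of radius $B/p^i$. For $p^i\le B^{9/10}$ they number $O((B/p^i)^{r-2})$, and these bounds sum to $O(B^{r-2})$. The remaining points number $O(B^{r/10})$, by trivial counting. ∎

### Proof of Theorem 1 for $d=2$

A coordinate projection reduces us to a hypersurface defined by a primitive form $\widetilde Q$ in $m+2$ variables, of rank $r$. By (T) and (H), we may assume that $r\ge3$ and $\|\widetilde Q\|\le B^{O(1)}$. Call a nonsingular quaternary form *hyperbolic* if it has a rational totally isotropic plane.

*Nonsingular quadrics.* Let $Q=\widetilde Q$, and take one primitive vector for each rational point. These vectors form a separated set unless $r=4$ and $Q$ is hyperbolic. Outside that case, Proposition 4.1 gives $N(X,B)\ll B^{r-2}$.

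In the hyperbolic case, the isotropic planes $W$ are parametrized by two conics in Plücker space. By the case $r=3$, there are $O(T)$ rational ones of height at most $T$. The points orthogonal to no other counted point form a separated set. Each remaining point lies in a plane $W$ with two independent integer vectors of size $O(B)$. Such a plane has $H(W)\ll B^2$ and contains $O(B^2/H(W))$ of our points. Hence $N(X,B)\ll B^2\log B$.

*Singular quadrics.* We first find an $r$-dimensional subspace of bounded height on which $\widetilde Q$ is an integer multiple of a primitive nonsingular form $Q$, with $\|\widetilde Q\|\ll\|Q\|^{O(1)}$.

Choose a bounded number of general integer vectors $w_0,\dots,w_l$ of bounded size. We require that $\widetilde Q(w_0)\ne0$ and that the values at the $w_i$ determine a quadratic form. We also require that each pair $w_0,w_i$ lies in an $r$-dimensional subspace of bounded height on which $\widetilde Q$ is nonsingular. If $Q_i$ is the corresponding primitive form, then
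$$\|\widetilde Q\|\ll H\big(\widetilde Q(w_0):\dots:\widetilde Q(w_l)\big)\le\prod_iH\big(\widetilde Q(w_0):\widetilde Q(w_i)\big)\ll\prod_i\|Q_i\|.$$
So one of these subspaces works.

After a bounded unimodular change of variables, we have $\widetilde Q(x,z)=gQ(x+\xi(z))$. Here $x\in\mathbb Z^r$, $g$ is a nonzero integer, and $\xi$ is a rational linear map with denominator $O(\|\widetilde Q\|^r)$. There are $O(B^{m+2-r})$ choices of $z$. For each of them we must count zeros of $Q$ in $\xi(z)+\mathbb Z^r$, within a ball of radius $O(B)$.

If $r\ge5$, Proposition 4.1 gives $O(B^{r-2})$ zeros. If $r\le4$, it gives the same bound for the nonzero zeros that are orthogonal to no other one. Every remaining nonzero zero $x$ is orthogonal to a primitive isotropic vector $v$ with $|v|\ll B$, obtained from a difference of two zeros. There are two possibilities.

* If $x\in\mathbb Qv$, these zeros number $O(\sum_vB/|v|)$. By the nonsingular case, this is $O(B\log B)$ for $r=3$. For $r=4$ it is $O(B^2)$, or $O(B^2\log B)$ if $Q$ is hyperbolic.
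* Otherwise $r=4$, the form $Q$ is hyperbolic, and $x$ and $v$ span an isotropic plane $W$ of height at most $B^{O(1)}$. By (L), $W$ contains $O(B/\lambda_1(W)+B^2/H(W))$ of our zeros, where $\lambda_1(W)\ll B$. Each isotropic vector lies in just two such planes. Summing both terms as above gives $O(B^2\log B)$.

A logarithm therefore appears only if $r=4$ and $Q$ is hyperbolic, or if $r=3$, $m\ge2$ and $Q$ is isotropic. In these cases $X$ contains infinitely many rational $(m-1)$-planes. This completes the proof of Theorem 1. ∎
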